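\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,booktabs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\dif}{\mathrm{d}}
\newcommand*{\E}{\mathbb{E}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\Set\{\}
\DeclarePairedDelimiterX\innerp[2]{\langle}{\rangle}{#1,#2}
\allowdisplaybreaks

\begin{document}
\title{Squares over quasirandom groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a quasipolynomial bound in the squares theorem over every finite $D$-quasirandom group $G$.
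A subset of $G^{2}$ of density $\delta\geq 4\exp(-c(\log D)^{1/3})$ contains many squares
\[
\Set{(x,y),(gx,y),(x,gy),(gx,gy)}
\]
of almost every side length $g$.
As $D\to\infty$, almost every side length occurs with density at least $\delta^{6}-o(1)$.
\end{abstract}
\maketitle

\section{Notation and background}
The subject of this article is the four-point case of the two-dimensional Szemer\'edi theorem in a non-commutative setting.
Throughout, $G$ is a non-trivial finite group.
Finite sets carry the uniform probability measure $\mu$, and averages $\E$, inner products, and $L^{p}$ norms are taken with respect to it.
Following Gowers \cite{Gow08}, we call $G$ \emph{$D$-quasirandom} if each of its non-trivial irreducible complex representations has dimension at least $D$.
We always assume $D\geq 2$.

The \emph{square} with base point $(x,y)\in G^{2}$ and \emph{side length} $g\in G$ is the configuration
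\[
\Set{(x,y),(gx,y),(x,gy),(gx,gy)}.
\]
It is \emph{non-trivial} if $g\neq 1_{G}$.
For functions $f_{0},\dotsc,f_{3}:G^{2}\to\R$ put
\[
c_{g} := \E_{x,y}\, f_{0}(x,y) f_{1}(gx,y) f_{2}(x,gy) f_{3}(gx,gy),
\qquad
\Lambda := \E_{g}\, c_{g}.
\]
We write $c_{g}(A)$ and $\Lambda(A)$ when all four functions equal $1_{A}$.

Omitting $(x,gy)$ from a square leaves a \emph{BMZ corner} \cite{BMZ97}, and omitting $(gx,gy)$ leaves a \emph{naive corner}.
Much is known about both triples over quasirandom groups.
Austin \cite{Aus16} showed that a set of density $\delta$ contains naive corners of almost every side length with density $\delta^{3}-O(D^{-c})$.
Quantifying a result of Bergelson, Robertson, and Zorin-Kranich \cite{BRZ}, he also obtained the density $\delta^{4}-O((\log D)^{-c})$ for BMZ corners.
Zorin-Kranich \cite{ZK} found BMZ corners of almost every side length in all dimensions, with a density supplied by the hypergraph removal lemma.
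Jaber, Lovett, and Ostuni \cite{JLO} proved that subsets of $\SL_{2}(\F_{p})^{2}$ without non-trivial BMZ corners have density $O(\exp(-c(\log p)^{1/4}))$.
Bounds of this \emph{quasipolynomial} shape were then established in abelian groups by Jaber, Liu, Lovett, Ostuni, and Sawhney \cite{JLLOS}.

The fourth point is a serious obstacle even in abelian groups.
Dense sets contain squares by the theorem of Furstenberg and Katznelson \cite{FK78}, and hypergraph removal \cite{Gow07} gives very weak bounds.
The problem of finding good ones is discussed in \cite[\S 4.2]{Pel} and \cite[\S 1]{JLLOS}.
We are not aware of a quasipolynomial bound for squares in any infinite family of groups.
The table records where such bounds are proved.
\begin{center}
\begin{tabular}{lcc}
\toprule
 & abelian & quasirandom \\
\midrule
corners & \cite{JLLOS} & \cite{JLO} \\
squares & --- & Corollary~\ref{cor:square-free} \\
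\bottomrule
\end{tabular}
\end{center}

In a general finite group one finds non-trivial squares by passing to an abelian subgroup \cite[Theorem A]{Aus16}.
This inherits the abelian bounds and says nothing about typical side lengths.
Nor can squares be obtained by projecting three-dimensional corners, as they can in the abelian case.
The reason is that $(gx,y)$ and $(x,gy)$ differ by $(g,g^{-1})$, which is not a homomorphic function of $g$.
We will turn this to our advantage.
The substitution $x'=gx$, $z=x^{-1}y$ gives, for any weight $\phi$,
\begin{equation}
\label{eq:change}
\E_{g}\, \phi(g) c_{g}
=
\E_{x,x',z}\, \phi(x'x^{-1}) f_{0}(x,xz) f_{3}(x',x'z) f_{1}(x',xz) f_{2}(x,x'z).
\end{equation}
The variable $z$ acts on $x$ in $f_{1}$ and on $x'$ in $f_{2}$, and in a quasirandom group this decouples the two factors.

\section{Main result}
\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ with the following property.
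Let $0<\delta\leq 1$ and $L:=\log(4/\delta)$, and let $G$ be a finite $D$-quasirandom group with $\log D\geq CL^{3}$.
Then every $A\subset G^{2}$ with $\mu(A)\geq\delta$ satisfies
\[
\mu\Set[\big]{ g\in G : c_{g}(A) \geq e^{-CL^{2}} } \geq 1-D^{-1/20}.
\]
\end{theorem}

\begin{corollary}
\label{cor:square-free}
If $G$ is $D$-quasirandom and $A\subset G^{2}$ contains no non-trivial square, then $\mu(A)\leq 4\exp(-c(\log D)^{1/3})$, where $c>0$ is absolute.
\end{corollary}

For $G=\SL_{2}(\F_{q})$ one can take $D=(q-1)/2$, so the bound is $O(\exp(-c(\log\abs{G})^{1/3}))$.
For every finite simple group of Lie type it is $O(\exp(-c(\log\abs{G})^{1/6}))$, since $\log D\gg(\log\abs{G})^{1/2}$ by \cite{LS74}.
For denser sets the number of squares is polynomial in the density.

\begin{theorem}
\label{thm:polynomial}
Let $G$ be $D$-quasirandom and $A\subset G^{2}$.
Then all but at most $D^{-1/32}\abs{G}$ elements $g\in G$ satisfy
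\[
c_{g}(A) \geq \mu(A)^{6} - O((\log D)^{-c}),
\]
where $c>0$ and the implied constant are absolute.
\end{theorem}

We do not obtain a power saving in $D$, which remains open even for BMZ corners, and we do not treat cubes of higher dimension.
Those exhibit a new phenomenon.
For $\vec a\in\SL_{2}(\F_{q})^{4}$ let $v_{i}$ be the first column of $a_{i}$, put $F(\vec a)=\det(v_{1},v_{2})\det(v_{3},v_{4})$, and let $F_{i}$ be the value of $F$ after $a_{i}$ is replaced by $ga_{i}$.
The identity $\det(gv,w)+\det(v,gw)=\tr(g)\det(v,w)$ gives $F_{1}+F_{2}=F_{3}+F_{4}$.
Thus the four neighbours of a vertex of the four-dimensional cube remain dependent, however large $D$ is.

As in \cite{ZK}, we separate the behaviour of typical side lengths from the total count.
The first is governed by a multiple weak mixing theorem, and the second is the main part of the work.

\begin{theorem}
\label{thm:mixing}
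Let $G$ be $D$-quasirandom and $f_{0},\dotsc,f_{3}:G^{2}\to[-1,1]$.
Then
\[
\E_{g} \abs{c_{g}-\Lambda} = O(D^{-1/16}).
\]
\end{theorem}

\begin{theorem}
\label{thm:count}
There are absolute constants $C_{1},C_{2}$ such that, in the notation of Theorem~\ref{thm:main}, $\log D\geq C_{1}L^{3}$ implies $\Lambda(A)\geq e^{-C_{2}L^{2}}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:square-free} assuming Theorems~\ref{thm:mixing} and~\ref{thm:count}]
By Markov's inequality, the set of $g$ with $c_{g}(A)<\Lambda(A)/2$ has density $O(D^{-1/16}e^{C_{2}L^{2}})$.
This is at most $D^{-1/20}$ if $C$ is large.
Since $D^{-1/20}<1/2$, the remaining set contains an element other than $1_{G}$.
Hence a set without non-trivial squares must violate the condition $\log D\geq CL^{3}$.
\end{proof}

\section{Tools}
From now on $G$ is $D$-quasirandom.
For a unitary representation $S$ of $G$ we denote by $P_{S}$ the projection onto the invariant vectors.
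The next two lemmas are consequences of the Schur orthogonality relations.

\begin{lemma}[{\cite[Corollary 3]{Aus15}}]
\label{lem:schur}
For every unitary representation $S$ and all vectors $u,v$,
\[
\E_{g} \abs{ \innerp{u}{S^{g}v} - \innerp{P_{S}u}{P_{S}v} }^{2} \leq D^{-1}\norm{u}^{2}\norm{v}^{2}.
\]
\end{lemma}

For the regular representation this yields Gowers's inequality \cite{Gow08}: if $\phi,\psi,\chi:G\to[-1,1]$, then
\begin{equation}
\label{eq:gowers}
\abs[\big]{ \E_{x,z}\, \phi(x)\psi(xz)\chi(z) - \E\phi\, \E\psi\, \E\chi } \leq D^{-1/2}.
\end{equation}

\begin{lemma}[{\cite[\S 4]{Aus16}}]
\label{lem:swap}
If $S,T$ are commuting unitary representations, then $\norm{\E_{g} S^{g^{-1}}T^{g}-P_{S}P_{T}}\leq D^{-1}$.
In particular,
\[
\abs[\big]{ \E_{g}\innerp{S^{g}u}{T^{g}v} - \innerp{P_{S}u}{P_{T}v} } \leq D^{-1}\norm{u}\norm{v}.
\]
\end{lemma}

A right action of $G$ on a finite set induces the representation $S^{g}F(\omega)=F(\omega g)$.
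The following is Austin's argument for naive corners \cite[\S 4]{Aus16}, stated for general actions.

\begin{lemma}
\label{lem:naive}
Let $S,T$ be induced by commuting actions on a finite set, and let $u,v$ be $[-1,1]$-valued functions on that set.
Then
\[
\norm[\big]{ \E_{g}\, S^{g}u\cdot T^{g}v - P_{S}u\cdot P_{T}v }_{2} = O(D^{-1/4}).
\]
\end{lemma}
\begin{proof}
Put $u_{0}=u-P_{S}u$.
The square of the left-hand side is
\[
\norm{\E_{g}\, S^{g}u_{0}\cdot T^{g}v}_{2}^{2}
=
\E_{h}\E_{g} \innerp{S^{g}(u_{0}\cdot S^{h}u_{0})}{T^{g}(v\cdot T^{h}v)},
\]
which is at most $4D^{-1}+\E_{h}\norm{P_{S}(u_{0}\cdot S^{h}u_{0})}_{2}$ by Lemma~\ref{lem:swap}.
On each orbit of the first action, $u_{0}$ has mean zero and $P_{S}(u_{0}\cdot S^{h}u_{0})$ is the inner product of $u_{0}$ and $S^{h}u_{0}$ over that orbit.
Lemma~\ref{lem:schur}, applied orbit by orbit, bounds the last average by $4D^{-1/2}$.
\end{proof}

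The next lemma is the form of decoupling that we need for counting.
Its error term does not depend on the set $\Omega$, which allows us to apply it to high moments.

\begin{lemma}
\label{lem:twist}
Let $G$ act on the right on a finite set $\Omega$, and let $\Phi,\Psi:G\times\Omega\to[-1,1]$.
Then
\[
\E_{\omega,z} \abs[\big]{ \E_{x}\Phi(x,\omega z)\Psi(xz,\omega) - \E_{x}\Phi(x,\omega z)\,\E_{y}\Psi(y,\omega) } = O(D^{-1/4}).
\]
\end{lemma}
\begin{proof}
Put $\Phi_{0}(x,\omega)=\Phi(x,\omega)-\E_{x'}\Phi(x',\omega)$, so that the quantity inside the absolute value is $\E_{x}\Phi_{0}(x,\omega z)\Psi(xz,\omega)$.
On $G^{2}\times\Omega$ let $S$ translate $\omega$, let $T$ translate $x_{1}$ and $x_{2}$ simultaneously on the right, and put
\[
u=\Phi_{0}(x_{1},\omega)\Phi_{0}(x_{2},\omega),
\qquad
v=\Psi(x_{1},\omega)\Psi(x_{2},\omega).
\]
The mean square of our quantity is $\E_{z}\innerp{S^{z}u}{T^{z}v}$.
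Since $P_{S}$ and $P_{T}$ commute, Lemma~\ref{lem:swap} bounds it by $4D^{-1}+\norm{P_{T}u}_{2}$.
Now $P_{T}u=\E_{w}\Phi_{0}(w,\omega)\Phi_{0}(x_{2}x_{1}^{-1}w,\omega)$ is a matrix coefficient of a function of mean zero, so $\norm{P_{T}u}_{2}\leq 4D^{-1/2}$ by Lemma~\ref{lem:schur}.
\end{proof}

The box norm of a function of two variables is given by
\[
\norm{f}_{\square}^{4} = \E_{x_{1},x_{2},y_{1},y_{2}} \prod_{i,j\in\Set{1,2}} f(x_{i},y_{j}).
\]
It dominates $\abs{\E f(x,y)\phi(x)\psi(y)}$ whenever $\abs{\phi},\abs{\psi}\leq 1$.

\begin{lemma}[Weak regularity lemma \cite{FK99}]
\label{lem:regularity}
For $f:G^{2}\to[0,1]$ and $0<\gamma<1/2$ there is a partition $\mathcal{P}$ of $G$ into at most $\exp(\gamma^{-O(1)})$ cells with $\norm{f-\E(f\mid\mathcal{P}\times\mathcal{P})}_{\square}\leq\gamma$.
\end{lemma}

We close with three elementary facts about moments.
The first two are versions of the decoupling and positivity steps of Kelley and Meka \cite{KM23}, which were transferred to graphs in \cite{KLM24}.

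\begin{lemma}
\label{lem:CS}
Let $\lambda$ be a non-negative measure on a finite set $I$, and let $k_{i}:U_{i}\times I\to\R$ for $i=1,2$.
Put $W_{ii'}(u,u')=\int k_{i}(u,\cdot)k_{i'}(u',\cdot)\,\dif\lambda$.
Then for every integer $j\geq 0$ we have $\E W_{ii}^{j}\geq 0$ and $(\E W_{12}^{j})^{2}\leq \E W_{11}^{j}\,\E W_{22}^{j}$.
\end{lemma}
\begin{proof}
The number $\E W_{ii'}^{j}$ is the inner product in $L^{2}(\lambda^{\otimes j})$ of $\E_{u}k_{i}(u,\cdot)^{\otimes j}$ and $\E_{u}k_{i'}(u,\cdot)^{\otimes j}$.
\end{proof}

\begin{lemma}
\label{lem:positivity}
Let $p$ and $1/\epsilon$ be positive integers with $p$ even.
If $\E W^{j}\geq 0$ for all $j\geq 0$ and $\norm{1+W}_{p/\epsilon}\leq 1+M\epsilon$, then $\norm{W}_{p}\leq e^{M}\epsilon$.
\end{lemma}
\begin{proof}
We have $e^{Mp}\geq \E(1+W)^{p/\epsilon}\geq \binom{p/\epsilon}{p}\E W^{p}\geq \epsilon^{-p}\,\E W^{p}$.
\end{proof}

\begin{lemma}
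\label{lem:tail}
Let $W\geq 0$, $n\geq 1$, $0<\rho\leq 1/(2n)$, and $0<\nu\leq 1$.
Suppose that $\E[W1_{E}]\leq M\mu(E)^{1-\rho}$ for all sets $E$ with $\mu(E)\geq\nu$.
Then
\[
\E W^{n} \leq 2M^{n}+\nu^{1/2}\norm{W}_{2n}^{n}.
\]
\end{lemma}
\begin{proof}
Taking $E=\Set{W>t}$ shows that $\mu(W>t)\leq\max(\nu,(M/t)^{1/\rho})$.
With $t_{0}=M\nu^{-\rho}$ this gives
\[
\E\min(W,t_{0})^{n} \leq M^{n}+\int_{M}^{\infty} nt^{n-1}(M/t)^{1/\rho}\,\dif t \leq 2M^{n}.
\]
The set $\Set{W>t_{0}}$ has measure at most $\nu$, and its contribution is estimated by the Cauchy--Schwarz inequality.
\end{proof}

\section{Multiple weak mixing}
Theorems~\ref{thm:mixing} and~\ref{thm:polynomial} both follow from one estimate.
It says that the two vertices $(gx,y)$ and $(x,gy)$ are controlled by the two-variable box norm, which is false in abelian groups.

\begin{proposition}
\label{prop:box}
Let $f_{0},\dotsc,f_{3}:G^{2}\to[-1,1]$ and $\phi:G\to[-1,1]$, and put $f_{4}(x',x)=\phi(x'x^{-1})$.
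Then
\[
\abs{\E_{g}\,\phi(g)c_{g}} \leq \min_{i\in\Set{1,2,4}}\norm{f_{i}}_{\square} + O(D^{-1/16}).
\]
\end{proposition}
\begin{proof}
On the set $G^{4}$ with coordinates $(x_{1},x_{2},x_{1}',x_{2}')$ let $S$ translate $x_{1},x_{2}$ on the right and let $T$ translate $x_{1}',x_{2}'$ on the right.
Put $P=P_{S}P_{T}$ and
\[
F_{1}=\prod_{i,j}f_{1}(x_{j}',x_{i}),
\qquad
F_{2}=\prod_{i,j}f_{2}(x_{i},x_{j}'),
\qquad
F_{4}=\prod_{i,j}f_{4}(x_{j}',x_{i}).
\]
For fixed $z$, the factors $f_{0}$ and $f_{3}$ in \eqref{eq:change} depend only on $x$ and only on $x'$, respectively.
The box norm bound, Jensen's inequality, and Lemma~\ref{lem:naive} therefore give
\[
\abs{\E_{g}\,\phi(g)c_{g}}^{4}
\leq \E_{z}\,\E[F_{4}\cdot S^{z}F_{1}\cdot T^{z}F_{2}]
= \E[F_{4}\cdot P_{S}F_{1}\cdot P_{T}F_{2}] + O(D^{-1/4}).
\]
On an orbit $\Set{(x_{1}s,x_{2}s,x_{1}'t,x_{2}'t): s,t\in G}$ the last three factors depend only on $ts^{-1}$, on $t$, and on $s$, respectively.
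Applying \eqref{eq:gowers} on each orbit we obtain
\[
\abs{\E_{g}\,\phi(g)c_{g}}^{4}
\leq \E[PF_{4}\cdot PF_{1}\cdot PF_{2}] + O(D^{-1/4})
\leq \min_{i}\norm{PF_{i}}_{1} + O(D^{-1/4}).
\]
It remains to show that $\norm{PF_{i}}_{1}\leq\norm{f_{i}}_{\square}^{4}+D^{-1/2}$.
We take $i=1$, the other cases being the same.
Write $h=x_{2}x_{1}^{-1}$, $h'=x_{2}'(x_{1}')^{-1}$, and $w_{x,h}(x')=f_{1}(x',x)f_{1}(x',hx)$.
Then $PF_{1}=\E_{x}\E_{x'}w_{x,h}(x')w_{x,h}(h'x')$, and Lemma~\ref{lem:schur} in the variable $h'$ yields
\[
\norm{PF_{1}}_{1} \leq \E_{x,h}(\E w_{x,h})^{2}+D^{-1/2} = \norm{f_{1}}_{\square}^{4}+D^{-1/2}.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Let $s(g)$ be the sign of $c_{g}-\Lambda$ and $\phi=(s-\E s)/2$.
Then $\E_{g}\abs{c_{g}-\Lambda}=2\,\E_{g}\phi(g)c_{g}$.
Since $\phi$ has mean zero, Lemma~\ref{lem:schur} gives
\[
\norm{f_{4}}_{\square}^{4}=\E_{x_{1},x_{2}}\big(\E_{x'}\phi(x'x_{1}^{-1})\phi(x'x_{2}^{-1})\big)^{2}\leq D^{-1},
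\]
and Proposition~\ref{prop:box} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polynomial}]
By Theorem~\ref{thm:mixing} and Markov's inequality it suffices to bound $\Lambda(A)$ from below.
Apply Lemma~\ref{lem:regularity} to $1_{A}$.
Let $P_{1},\dotsc,P_{M}$ be the cells and $\bar f(i,j)$ the density of $A$ on $P_{i}\times P_{j}$.
Below, the indices $i,j,i',j'$ are independent and take the value $l$ with probability $\mu(P_{l})$.
Put
\[
H_{z}(i,j)=\frac{\E_{x}1_{A}(x,xz)1_{P_{i}}(x)1_{P_{j}}(xz)}{\mu(P_{i})\mu(P_{j})},
\qquad
F_{z}=\min(H_{z},1),
\qquad
\bar F=\E_{z}F_{z}.
\]
Then $\bar F\leq\E_{z}H_{z}=\bar f$.
By Lemma~\ref{lem:schur}, $\E_{x}1_{P_{i}}(x)1_{P_{j}}(xz)$ differs from $\mu(P_{i})\mu(P_{j})$ by at most $D^{-1/2}$ on average over $z$.
Hence $\E\bar F\geq\mu(A)-M^{2}D^{-1/2}$.

By Proposition~\ref{prop:box} we may replace $f_{1}$ and $f_{2}$ in $\Lambda(A)$ by $\E(1_{A}\mid\mathcal{P}\times\mathcal{P})$ at a cost of $2\gamma+O(D^{-1/16})$.
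By \eqref{eq:change} the resulting expression is
\begin{multline*}
\E\, H_{z}(i,j)H_{z}(i',j')\bar f(i',j)\bar f(i,j')\\
\geq
\E\, F_{z}(i,j)F_{z}(i',j')F_{z}(i',j)F_{z}(i,j')\cdot\bar F(i',j)\bar F(i,j').
\end{multline*}
Exchanging $j$ and $j'$ shows that the last two factors can be replaced by $\bar F(i,j)\bar F(i',j')$.
Averaging the two versions and using the inequality of arithmetic and geometric means, we get the lower bound
\[
\E_{z}\norm{F_{z}\bar F^{1/2}}_{\square}^{4}
\geq (\E\, F_{z}\bar F^{1/2})^{4}
= (\E\bar F^{3/2})^{4}
\geq (\E\bar F)^{6}.
\]
Thus $\Lambda(A)\geq\mu(A)^{6}-6M^{2}D^{-1/2}-2\gamma-O(D^{-1/16})$.
We may assume that $D$ is large, and we take $\gamma=(\log D)^{-c}$ with $c$ so small that $M\leq D^{1/8}$.
\end{proof}

\section{Counting squares}
The regularity lemma is too expensive for Theorem~\ref{thm:count}.
We proceed as follows.
\begin{enumerate}
\item Localize $x$, $y$, and $x^{-1}y$ so that $A$ has no further density increments.
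\item\label{step:upper} Deduce upper bounds for high moments of codegrees.
\item\label{step:flat} Show that a decoupled count of the ways to complete a point to a square is nearly constant.
\item Compare the decoupled count with the true one using Lemma~\ref{lem:twist}.
\end{enumerate}
Containers with three sides are used for corners in \cite{JLLOS}.
Step~\ref{step:upper} is a relative sifting estimate in the sense of that article, and it rests on the densification idea of Conlon, Fox, and Zhao \cite{CFZ14}.
Step~\ref{step:flat} is in the spirit of the counting lemmas in \cite{KLM24,FHHK}.

Let $1/\epsilon\geq 2$ be an integer, which will be fixed as an absolute constant after Proposition~\ref{prop:flat}.
Let $p$ be the least even integer with $p\geq 4L$, and put
\[
n=p/\epsilon^{3},
\qquad
\theta=1/(6n),
\qquad
\sigma=D^{-1/2}.
\]
Since $(1+\epsilon)^{n}\geq 2^{4L/\epsilon^{2}}$, we have
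\begin{equation}
\label{eq:n-large}
2e^{2L}(1+\epsilon)^{-n}\leq\epsilon.
\end{equation}
The constants in $O(L^{2})$ and $O(L^{3})$ may depend on $\epsilon$, while those in $O(\epsilon)$ may not.
A quantity is \emph{negligible} if it is bounded by $e^{O(L^{3})}D^{-1/4}$.
We choose $C_{1}$ last, so that every negligible quantity below is smaller than every quantity of the form $e^{-O(L^{2})}$ that it is compared with.

For sets $X,Y,Z\subset G$ with densities $\xi,\eta,\zeta$ write
\[
B=\Set{(x,y): x\in X,\ y\in Y,\ x^{-1}y\in Z},
\qquad
m=\xi\eta\zeta.
\]
Choose $X,Y,Z$ so as to maximize
\begin{equation}
\label{eq:potential}
\frac{\mu(A\cap B)}{(m+\sigma)^{1-\theta}}.
\end{equation}
The choice $X=Y=Z=G$ shows that the maximum is at least $\delta/2$, and $\mu(B)\leq m+\sigma$ by \eqref{eq:gowers}.
Hence $(m+\sigma)^{\theta}\geq\delta/2$, and therefore
\[
m\geq e^{-O(L^{2})},
\qquad
\alpha:=\frac{\mu(A\cap B)}{m}\geq\frac{\delta}{2}(m+\sigma)^{-\theta}\geq e^{-L}.
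\]
From now on we replace $A$ by $A\cap B$.
Define functions of mean $1$ on $X\times Y$, $X\times Z$, and $Y\times Z$ by
\[
f(x,y)=\frac{1_{A}(x,y)}{\alpha\zeta},
\qquad
a(x,z)=\frac{1_{A}(x,xz)}{\alpha\eta},
\qquad
b(y,z)=\frac{1_{A}(yz^{-1},y)}{\alpha\xi}.
\]

\begin{lemma}
\label{lem:spread}
Let $h:U\times V\to[0,\infty)$ be one of $f,a,b$ or the transpose of one of them.
\begin{enumerate}
\item\label{h:majorant} We have $h\leq e^{L}\tau$ for a function $\tau:U\times V\to[0,1/m]$ such that $\abs{\E(\tau-1)\phi(u)\psi(v)}\leq\sigma/m$ whenever $\abs{\phi},\abs{\psi}\leq 1$.
\item\label{h:spread} If $0\leq\phi,\psi\leq 1$, then $\E\, h(u,v)\phi(u)\psi(v)\leq(\E\phi\,\E\psi+\sigma/m)^{1-\theta}$.
\item\label{h:degree} For every $u\in U$ we have $\E_{v}h(u,v)\geq 1-\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
For \eqref{h:majorant} take $\tau$ to be $1_{Z}(x^{-1}y)/\zeta$, $1_{Y}(xz)/\eta$, or $1_{X}(yz^{-1})/\xi$, and use \eqref{eq:gowers}.

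If $\phi$ and $\psi$ are indicator functions, then \eqref{h:spread} follows by shrinking $U$ and $V$ in \eqref{eq:potential}.
In general, write $\phi$ and $\psi$ as averages of indicator functions and use the concavity of $t\mapsto(t+\sigma/m)^{1-\theta}$.

For \eqref{h:degree} delete the element $u$ from $U$ and put $t=1/\abs{U}$.
Maximality in \eqref{eq:potential} gives
\[
1-t\,\E_{v}h(u,v)
\leq \Big(1-\frac{tm}{m+\sigma}\Big)^{1-\theta}
\leq 1-(1-\theta)\frac{tm}{m+\sigma},
\]
and $(1-\theta)m/(m+\sigma)\geq 1-\epsilon$.
\end{proof}

For $h$ as above define the codegrees
\[
d_{r}^{h}(u_{1},\dotsc,u_{r})=\E_{v\in V}\prod_{i=1}^{r}h(u_{i},v).
\]
The function $h$ is supported on a sparse set, so its neighbourhoods cannot be inserted into Lemma~\ref{lem:spread}\eqref{h:spread} without a large loss.
The majorant $\tau$ lets us avoid this.

\begin{proposition}
\label{prop:upper}
For $r\leq 3$ we have $\norm{d_{r}^{h}}_{n}\leq 1+O(\epsilon)$.
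\end{proposition}
\begin{proof}
Write $d_{r}=d_{r}^{h}$.
In the average of $\prod_{i\leq r}\prod_{j\leq 2n}\tau(u_{i},v_{j})$ we replace the factors by $1$ one at a time.
When all variables except $u_{i}$ and $v_{j}$ are frozen, the other factors form a function of $u_{i}$ times a function of $v_{j}$.
By Lemma~\ref{lem:spread}\eqref{h:majorant} the total error is negligible, so $\norm{d_{r}}_{2n}\leq 2e^{3L}$.

Put $\nu=(2e^{3L})^{-2n}=e^{-O(L^{2})}$.
We claim that for $0\leq r\leq 3$, every $\phi:U^{r}\to[0,1]$, and every $s\geq\max(\nu,\E\phi)$,
\begin{equation}
\label{eq:restricted}
\E[\phi\, d_{r}] \leq (1+O(\epsilon))\, s^{(1-\theta)^{r}}.
\end{equation}
Given this, Lemma~\ref{lem:tail} with $\rho=3\theta$ yields $\E d_{r}^{n}\leq 2(1+O(\epsilon))^{n}+1$, which proves the proposition.

We prove \eqref{eq:restricted} by induction on $r$, the case $r=0$ being trivial.
We may assume $s\leq 1$.
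For $\vec u\in U^{r-1}$ and $v\in V$ put
\[
w(\vec u,v)=\E_{u}\phi(\vec u,u)h(u,v),
\qquad
\kappa(\vec u)=\max\big(\E_{u}\phi(\vec u,u),\epsilon s\big)^{1-\theta}.
\]
Then $\epsilon\nu\leq\kappa\leq 1$, and $\E\kappa\leq(1+\epsilon)s^{1-\theta}$ by Jensen's inequality.

Fix $\vec u$.
If $V'\subset V$ has relative density $t\geq\nu':=\sigma/(m\epsilon^{2}\nu)$, then Lemma~\ref{lem:spread}\eqref{h:spread} gives $\E_{v}[w1_{V'}]\leq(1+\epsilon)\kappa t^{1-\theta}$.
Since $w\leq e^{L}/m$, Lemma~\ref{lem:tail} shows that
\begin{equation}
\label{eq:w-moment}
\E_{v}w^{n}\leq 2(1+\epsilon)^{n}\kappa^{n}+(\nu')^{1/2}(e^{L}/m)^{n},
\end{equation}
and the last term is negligible.

Let $\gamma=(1+\epsilon)^{2}$.
The pointwise inequality $w\leq\gamma\kappa+(\gamma\kappa)^{1-n}w^{n}$ implies
\begin{equation}
\label{eq:split}
\E[\phi\, d_{r}]
=\E_{\vec u,v}\, w\prod_{i<r}h(u_{i},v)
\leq \gamma\,\E[\kappa\, d_{r-1}]
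+ e^{2L}\,\E_{\vec u,v}\,(\gamma\kappa)^{1-n}w^{n}\prod_{i<r}\tau(u_{i},v).
\end{equation}
The inductive hypothesis, with $\kappa$ in place of $\phi$ and $(1+\epsilon)s^{1-\theta}$ in place of $s$, bounds the first term by $(1+O(\epsilon))s^{(1-\theta)^{r}}$.

For the second term we expand
\[
(\gamma\kappa)^{1-n}w^{n}
=\E_{u_{1}',\dotsc,u_{n}'}\Big((\gamma\kappa(\vec u))^{1-n}\prod_{j=1}^{n}\phi(\vec u,u_{j}')\Big)\Big(\prod_{j=1}^{n}h(u_{j}',v)\Big).
\]
This is an average of products of a function of $\vec u$ and a function of $v$, both bounded by $e^{O(L^{3})}$.
By Lemma~\ref{lem:spread}\eqref{h:majorant} the factors $\tau(u_{i},v)$ in \eqref{eq:split} can therefore be removed one at a time at a negligible cost.
By \eqref{eq:w-moment} and \eqref{eq:n-large}, what remains is at most $\epsilon\gamma\,\E\kappa$ plus a negligible quantity.
As $\nu\leq s\leq 1$, this is $O(\epsilon)s^{(1-\theta)^{r}}$, and \eqref{eq:restricted} follows.
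\end{proof}

For $(x',y',z)\in X\times Y\times Z$ define
\[
K(x',y',z)=\E_{x\in X}\, a(x,z)f(x',xz)f(x,y').
\]
Note that $a(x,z)\neq 0$ forces $xz\in Y$.
When $y'=x'z$, the function $K$ is a normalized count of the squares with opposite vertices $(x,xz)$ and $(x',y')$ whose first three vertices lie in $A$.
We first study it with $y'$ chosen independently of $x'$ and $z$.

\begin{proposition}
\label{prop:flat}
We have $\norm{K-1}_{L^{p}(X\times Y\times Z)}=O(\epsilon)$.
\end{proposition}
\begin{proof}
In this proof the variables $x,y,z$ range over $X,Y,Z$.
We use Lemma~\ref{lem:positivity} three times.

Let $h$ be as in Lemma~\ref{lem:spread}.
The function $W=d_{1}^{h}-1+\epsilon$ is non-negative by part \eqref{h:degree} of that lemma, and $\norm{1+W}_{n}\leq 1+O(\epsilon)$ by Proposition~\ref{prop:upper}.
Hence
\begin{equation}
\label{eq:degree}
\norm{d_{1}^{h}-1}_{p/\epsilon^{2}}=O(\epsilon).
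\end{equation}

Next consider $W^{h}(u_{1},u_{2})=\E_{v}(h(u_{1},v)-1)(h(u_{2},v)-1)$.
Its moments are non-negative by Lemma~\ref{lem:CS}, and
\[
1+W^{h}=d_{2}^{h}-(d_{1}^{h}(u_{1})-1)-(d_{1}^{h}(u_{2})-1).
\]
By Proposition~\ref{prop:upper}, \eqref{eq:degree}, and Lemma~\ref{lem:positivity} we get $\norm{W^{h}}_{p/\epsilon}=O(\epsilon)$.
Write $\tilde f=f-1$ and
\[
R(x',z)=\E_{y}\, b(y,z)\tilde f(x',y),
\qquad
R'(y',z)=\E_{x}\, a(x,z)\tilde f(x,y').
\]
We have $R=\E_{y}(b(y,z)-1)\tilde f(x',y)+(d_{1}^{f}(x')-1)$.
Lemma~\ref{lem:CS} bounds the first summand in terms of $W^{h}$, where $h$ is $f$ or the transpose of $b$.
The same argument applies to $R'$, so
\begin{equation}
\label{eq:R}
\norm{R}_{p/\epsilon}+\norm{R'}_{p/\epsilon}=O(\epsilon).
\end{equation}

Finally, let $d(z)=\E_{x}a(x,z)=\E_{y}b(y,z)$, which obeys \eqref{eq:degree}, and put
\begin{align*}
Q(x_{1},x_{2},z)&=\E_{y}\, b(y,z)\tilde f(x_{1},y)\tilde f(x_{2},y),\\
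Q'(y_{1},y_{2},z)&=\E_{x}\, a(x,z)\tilde f(x,y_{1})\tilde f(x,y_{2}).
\end{align*}
The moments of $Q$ are non-negative, by Lemma~\ref{lem:CS} for each fixed $z$.
Moreover,
\[
1+Q=J-(d(z)-1)-R(x_{1},z)-R(x_{2},z),
\qquad
J:=\E_{y}\, b(y,z)f(x_{1},y)f(x_{2},y).
\]
Expanding the $n$-th power and using H\"older's inequality, we find
\[
\E J^{n}
=\E_{y_{1},\dotsc,y_{n}}\Big(\E_{x}\prod_{j}f(x,y_{j})\Big)^{2}\Big(\E_{z}\prod_{j}b(y_{j},z)\Big)
\leq\norm{d_{3}^{f}}_{n}^{2n/3}\norm{d_{3}^{b^{\top}}}_{n}^{n/3}.
\]
Together with Proposition~\ref{prop:upper}, \eqref{eq:degree}, and \eqref{eq:R} this gives $\norm{1+Q}_{p/\epsilon}\leq 1+O(\epsilon)$.
Hence $\norm{Q}_{p}=O(\epsilon)$ by Lemma~\ref{lem:positivity}, and likewise $\norm{Q'}_{p}=O(\epsilon)$.

The substitution $y=xz$ turns an average over $x$ with weight $a(x,z)$ into an average over $y$ with weight $b(y,z)$.
Therefore
\[
K-1=(d(z)-1)+R(x',z)+R'(y',z)+\E_{x}\, a(x,z)\tilde f(x',xz)\tilde f(x,y').
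\]
To the last term we apply Lemma~\ref{lem:CS} for each fixed $z$, with $\lambda$ the measure of density $a(\cdot,z)$ on $X$, and then the Cauchy--Schwarz inequality in $z$.
This bounds its $L^{p}$ norm by $\norm{Q}_{p}^{1/2}\norm{Q'}_{p}^{1/2}=O(\epsilon)$.
The other terms are covered by \eqref{eq:degree} and \eqref{eq:R}.
\end{proof}

We now fix $\epsilon$ so that $\norm{K-1}_{p}\leq 1/4$.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Extend $f$, $a$, and $K$ by zero, and let all variables range over $G$.
For $0\leq j\leq p$ let $G$ act on $\Omega=G^{j}$ by right translation in every coordinate, and put
\[
\Phi(x',\omega)=1_{X}(x')\prod_{i=1}^{j}f(x',\omega_{i}),
\qquad
\Psi(y',\omega)=1_{Y}(y')\prod_{i=1}^{j}f(\omega_{i},y').
\]
Expanding the $j$-th power of $K$ gives
\begin{multline*}
\E_{x',z}\, 1_{B}(x',x'z)K(x',x'z,z)^{j}\\
=\E_{\omega,z}\Big(1_{Z}(z)\prod_{i=1}^{j}\xi^{-1}a(\omega_{i},z)\Big)\,\E_{x'}\Phi(x',\omega z)\Psi(x'z,\omega).
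\end{multline*}
The bracket and the functions $\Phi,\Psi$ are bounded by $e^{O(L^{3})}$.
By Lemma~\ref{lem:twist} we can replace $x'z$ on the right-hand side by an independent variable $y'$ at a negligible cost.
The result is $m$ times the average of $K^{j}$ over $X\times Y\times Z$.
Summing with binomial coefficients, we obtain
\[
\E_{x',z}\, 1_{B}(x',x'z)\big(K(x',x'z,z)-1\big)^{p}\leq 2m\,4^{-p}.
\]
Consequently, the points $(x',x'z)\in B$ with $K(x',x'z,z)<1/2$ form a set of measure at most $2m2^{-p}\leq\alpha m/2$.
This is half the measure of $A$.
By \eqref{eq:change} and the definitions of $a$, $f$, and $K$,
\[
\Lambda(A)
=\xi\cdot\alpha\eta\cdot(\alpha\zeta)^{2}\;\E_{x',z}\, 1_{A}(x',x'z)K(x',x'z,z)
\geq\frac{\alpha^{4}m^{3}}{4}
\geq e^{-O(L^{2})}.
\qedhere
\]
\end{proof}

\end{document}
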